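\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{prob}{Problem}
\newtheorem*{Definition}{Definition}

\title{Optimal transcendence measures for almost all points, uniformly in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent ABSTRACT --
Let $\xi$ be a point of $\bR^m$, and let $N$ be the number of monomials of degree at most $d$ in $m$ variables. We ask how small $|P(\xi)|$ can be for a non-zero integer polynomial $P$ of degree at most $d$ and height at most $H$, when $d$ and $H$ both vary. We show that, for almost every $\xi$ and every $\varepsilon>0$,
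$$
|P(\xi)|\ge H^{-(1+\varepsilon)(N-1)}(3d)^{-cN}
$$
with $c=c(\xi,\varepsilon)$. Thus the exponent of the box principle is optimal uniformly in the degree, in any number of variables. Complex and inhomogeneous versions are also obtained. We deduce the exact leading constant in Chudnovsky's problem on the transcendence type of almost all points.

\vskip 9mm

\section{Introduction and results}

Sprind\v zuk \cite{Sp} showed that, for almost every real number $\xi$, every $d\ge1$ and every $\varepsilon>0$, only finitely many integer polynomials $P$ of degree at most $d$ satisfy
$$
|P(\xi)|\le H(P)^{-d-\varepsilon}.
$$
Here the height $H(P)$ is the largest absolute value of a coefficient of $P$. The theorem of Kleinbock and Margulis \cite{KM} extends this to polynomials in $m$ variables, the exponent $d$ being replaced by $N-1$, where
$$
N=N(d)=\binom{d+m}{m}.
$$
Finer results for fixed $d$ are in \cite{BKM}. These statements do not say how the finite set of exceptions depends on $d$. In transcendence theory, however, the degree and the height usually grow together, and one needs a lower bound valid for all polynomials at once.

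Let $\bK$ be $\bR$ or $\bC$, and put $\kappa=1$ or $\kappa=2$ accordingly. For $\xi\in\bK^m$ and positive integers $d,H$, set
$$
\omega(\xi;d,H)=\max_P\ \log\frac1{|P(\xi)|},
$$
where $P$ runs over the non-zero elements of $\bZ[X_1,\dots,X_m]$ of total degree at most $d$ and height at most $H$. The box principle, applied to the $(H+1)^N$ polynomials with coefficients in $\{0,\dots,H\}$, gives for every $\xi$
\begin{equation}\label{box}
\omega(\xi;d,H)\ge\Big(\frac N\kappa-1\Big)\log H-d\log\max(1,|\xi|)-\log(6N),
\end{equation}
where $|\xi|=\max|\xi_i|$. Our main result is a matching upper bound. Its error term involves
$$
E(d,H)=\sqrt{\log(3dH)\,\log(3d\log 3H)} .
$$

\begin{thm}
Let $m\ge1$. For almost every $\xi\in\bR^m$ there is a constant $c$ such that
$$
\omega(\xi;d,H)\le (N-1)\log H+c\,N E(d,H)
$$
for all $d\ge1$ and all $H\ge1$.
\end{thm}

For every $\varepsilon>0$ we have $E(d,H)\le\varepsilon\log H+O_\varepsilon(\log 3d)$. Hence, for almost every $\xi\in\bR^m$, every non-zero integer polynomial $P$ of degree at most $d$ and height at most $H$ satisfies
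\begin{equation}\label{unif}
|P(\xi)|\ge H^{-(1+\varepsilon)(N-1)}(3d)^{-cN},\qquad c=c(\xi,\varepsilon).
\end{equation}
Moreover $\omega(\xi;d,H)\sim(N-1)\log H$ as soon as $\log H/\log 3d$ tends to infinity.

In one variable, bounds of the shape $\exp(-a\,d\log H-b\,d\log 3d)$ are known for almost all $\xi$; see Chapter 8 of Bugeaud's monograph \cite{Bu} and the survey \cite{AB}. The best value of $a$ in the literature is, as far as we know, $2+\varepsilon$. The question of a version of Sprind\v zuk's theorem which is uniform in the degree, that is, of reaching $a=1+\varepsilon$, is raised in \cite{Bu}. The case $m=1$ of \eqref{unif} answers it.

In several variables much less was known. Write $t(P)=\deg P+\log H(P)$ for the size of $P$. Nesterenko \cite{Ne} proved that $\log|P(\xi)|\ge-c\,t(P)^{m+2}$ for almost every $\xi\in\bR^m$, with exponent $2$ when $m=1$. Chudnovsky's conjecture \cite{Ch} that the right exponent is $m+1$ was established by Amoroso \cite{Am} in $\bC^m$ and by Mikhailov \cite{Mi} in $\bR^m$, with an unspecified constant $c$. Gasbarri \cite{Ga} obtained bounds which are linear in $\log H$, at the price of a larger power of the degree. Theorem 1 is linear in $\log H$, and the coefficient of $\log H$ is the exact one for every $d$.

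We do not claim that the error term is optimal. In particular, it is as large as the main term when $H$ is bounded by a fixed power of $d$. We leave open the following

\begin{prob}
Does Theorem 1 remain true with $\log(3d\log 3H)$ in place of $E(d,H)$?
\end{prob}

At complex points one more error term appears.

\begin{thm}
Let $m\ge1$. For almost every $\xi\in\bC^m$ there is a constant $c$ such that
$$
\omega(\xi;d,H)\le\Big(\frac N2-1\Big)\log H+c\,N\Big(E(d,H)+\frac{\log H}{d}\Big)
$$
for all $d\ge1$ and all $H\ge1$.
\end{thm}

The new term is smaller than $\varepsilon N\log H$ for all but finitely many $d$. For each fixed $d$, Kleinbock \cite{Kl} has shown that $\omega(\xi;d,H)=(N/2-1+o(1))\log H$ for almost every $\xi\in\bC^m$. The two results together give the complex analogue of \eqref{unif}, namely $|P(\xi)|\ge H^{-(N/2-1)-\varepsilon N}(3d)^{-cN}$.

Theorems 1 and 2 turn the estimates of Amoroso and Mikhailov into an asymptotic formula. They do the same for the order function $O(u\,|\,\xi)$ of Mahler \cite{Ma}, whose generic order of magnitude was found in \cite{Ne}. For a transcendental number $\xi$, this function is the maximum of $-\log|P(\xi)|$ over the non-zero $P\in\bZ[X]$ with $2^{\deg P}L(P)\le u$. The length $L(P)$ is the sum of the absolute values of the coefficients of $P$.

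\begin{thm}
For almost every $\xi\in\bK^m$ we have, as $t$ tends to infinity,
$$
\max_{P\ne0,\ t(P)\le t}\log\frac1{|P(\xi)|}
=\frac{m^m}{\kappa\, m!\,(m+1)^{m+1}}\,t^{m+1}+O\big(t^{m+1/2}\sqrt{\log t}\,\big).
$$
For almost every $\xi\in\bK$ we have $O(u\,|\,\xi)\sim(\log u)^2/(4\kappa\log2)$ as $u$ tends to infinity.
\end{thm}

Our last statement concerns inhomogeneous approximation.

\begin{thm}
For almost every $\xi\in\bR^m$ there is a constant $c$ with the following property. For all $d\ge1$, $H\ge1$ and $\beta\in[-1,1]$, there is an integer polynomial $P$, possibly zero, of degree at most $d$ and height at most $H$ such that
$$
|P(\xi)-\beta|\le H^{-(N-1)}e^{c\,NE(d,H)} .
$$
\end{thm}

The exponent $N-1$ is again optimal, since at most $5(2H+1)^{N-1}$ of these polynomials satisfy $|P(\xi)|\le2$.

The constants in the non-divergence estimate of \cite{KM} grow exponentially with the dimension of the lattices, which is $N$ here, and we do not use that estimate. We show in Section 2 that, at almost every point, the small values of a family of polynomials leave no long gap on the logarithmic scale. In Section 3 the remaining gaps are shortened by multiplying by polynomials in one variable. A single very small value then forces a long chain of values of regularly decreasing size. In Section 4 we use this chain as a numeration system, and it produces more polynomials of bounded degree and height than there are. The notion of a good function and the selection of maximal cubes in Section 2 are modelled on \cite{KM}. The idea of combining several small polynomials by the box principle goes back to \cite{Sp}.

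\medskip
Throughout, constants depend at most on $m$ and on the point or the cube under consideration. We discard the null set of points whose coordinates are algebraically dependent. The {\it level} of a non-zero integer polynomial $P$ at $\xi$ is then the real number $-\log|P(\xi)|$. Levels add under multiplication, and $L(PQ)\le L(P)L(Q)$.

\section{Gaps between small values}

We identify $\bK^m$ with $\bR^n$, where $n=\kappa m$, and write $\vol$ for Lebesgue measure. Cubes are closed, with sides parallel to the axes. The dyadic subcubes of a cube $U$ are $U$ itself and the cubes obtained from it by repeated halving. We put $\|f\|_B=\sup_B|f|$.

\subsection{A stopping time estimate}

\begin{Definition}
Let $v>0$. A continuous function $f:U\to\bC$ is $v$-good on the cube $U$ if
$$
\vol\{x\in B\,;\ |f(x)|\le e^{-uv}\|f\|_B\}\le e^{-u}\vol(B)
$$
for every dyadic subcube $B$ of $U$ and every $u\ge1$.
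\end{Definition}

The point of the next lemma is that its bound does not depend on the number of functions.

\begin{lem}
Let $\cF$ be a finite family of $v$-good functions on $U$, and let $\delta>0$ satisfy $\|f\|_U>\delta$ for all $f\in\cF$. Let $u\ge1$. Denote by $Z$ the set of points $x\in U$ such that $|f(x)|\le\delta$ for some $f\in\cF$, while no $f\in\cF$ satisfies
$$
e^{-uv}\delta<|f(x)|\le\delta .
$$
Then $\vol(Z)\le2^ne^{-u}\vol(U)$.
\end{lem}

\begin{proof}
Call a dyadic subcube $B$ {\it small} if $\|f\|_B\le\delta$ for some $f\in\cF$. Let $\cB$ be the set of small cubes which are maximal for inclusion. They have disjoint interiors, and $U$ is not one of them. For each $B\in\cB$, fix $f_B\in\cF$ with $\|f_B\|_B\le\delta$. The dyadic parent $B^*$ of $B$ is not small, so that $\|f_B\|_{B^*}>\delta$.

Let $x\in Z$. Some $f\in\cF$ satisfies $|f(x)|\le e^{-uv}\delta<\delta$. By continuity $x$ lies in a small cube, hence in some $B\in\cB$. Then $|f_B(x)|\le\delta$, and the definition of $Z$ forces
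$$
|f_B(x)|\le e^{-uv}\delta\le e^{-uv}\|f_B\|_{B^*}.
$$
Since $f_B$ is $v$-good, it follows that
$$
\vol(Z\cap B)\le e^{-u}\vol(B^*)=2^ne^{-u}\vol(B).
$$
Summing over $B\in\cB$ gives the result.
\end{proof}

\subsection{Integer polynomials}

We use the Remez inequality of Brudnyi and Ganzburg \cite{BG}. If $B\subset\bR^n$ is a convex body, $Z\subset B$ has positive measure and $p$ is a real polynomial of degree at most $d$ on $\bR^n$, then
\begin{equation}\label{remez}
\|p\|_B\le\Big(\frac{4n\vol(B)}{\vol(Z)}\Big)^d\|p\|_Z .
\end{equation}

\begin{lem}
{\rm (i)} Let $U$ be a cube in $\bK^m$. There is a constant $c$ such that, for all $d\ge1$, every $P\in\bC[X_1,\dots,X_m]$ of degree at most $d$ having a coefficient of modulus at least $1$ is $cd$-good on $U$ and satisfies $\|P\|_U>e^{-cd}$.

\noindent
{\rm (ii)} Let $U$ be a cube in $\bK$ contained in the open unit disc. There is a constant $c$ such that, for all $h\ge1$, every $Q\in\bZ[X]$ with $Q(0)\ne0$ and $L(Q)\le e^h$ is $ch$-good on $U$ and satisfies $\|Q\|_U>e^{-ch}$.
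\end{lem}

\begin{proof}
(i) Let $B$ be a subcube of $U$. After multiplying $P$ by a number of modulus $1$, we may assume that $\|P\|_B=\|{\rm Re}\,P\|_B$. Applying \eqref{remez} to ${\rm Re}\,P$, we see that the set where $|P|\le e^{-uv}\|P\|_B$ has measure at most $4ne^{-uv/d}\vol(B)$ in $B$. Hence $P$ is $v$-good for $v\ge(1+\log4n)d$.

Next, let $I$ be a segment of length $s$ in the disc $|z|\le\rho$, and let $p$ be a polynomial of degree at most $d$ in one variable. Lagrange interpolation at $d+1$ equally spaced points of $I$ gives
$$
\max_{|z|=1}|p(z)|\le\|p\|_I\sum_{i=0}^d\frac{(1+\rho)^d}{(s/d)^d\,i!\,(d-i)!}\le\Big(\frac{2e(1+\rho)}s\Big)^d\|p\|_I .
$$
The cube $U$ contains a product of $m$ segments, so we may apply this in each variable. The maximum of $|P|$ on the unit torus is at least $1$, and the lower bound for $\|P\|_U$ follows.

(ii) Choose $\rho<1$ such that $U$ lies in the disc $|z|<\rho$. Write $Q=RG$, where $R$ is the monic polynomial formed with the zeros of $Q$ in $|z|\le\rho$, counted with multiplicity. We have $|Q(0)|\ge1$ and $|Q|\le e^h$ on the unit circle. By Jensen's formula, the degree $k$ of $R$ is at most $h/\log(1/\rho)$. The maximum principle then gives
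$$
|G(z)|\le e^h(1-\rho)^{-k}\le e^{c_1h}\qquad(|z|\le1).
$$
Moreover $|G(0)|\ge1$, since $|R(0)|\le1$. The function $c_1h-\log|G|$ is therefore harmonic and non-negative in $|z|<\rho$, and is at most $c_1h$ at the origin. By Harnack's inequality it is at most $c_2h$ on $U$. Thus
$$
e^{-c_2h}|R|\le|Q|\le e^{c_1h}|R|\quad\text{on }U.
$$
By (i), the polynomial $R$ is $c_3h$-good and $\|R\|_U>e^{-c_3h}$. For $u\ge1$ and $c=c_1+c_2+c_3$, the inequality $|Q(x)|\le e^{-uch}\|Q\|_B$ implies $|R(x)|\le e^{-uc_3h}\|R\|_B$. Both assertions follow.
\end{proof}

For positive integers $d,\ell,k,h$, put
$$
\begin{aligned}
\cP(d,\ell)&=\{P\in\bZ[X_1,\dots,X_m]\,;\ P\ne0,\ \deg P\le d,\ L(P)\le e^\ell\},\\
\cQ(k,h)&=\{Q\in\bZ[X]\,;\ Q(0)\ne0,\ \deg Q\le k,\ L(Q)\le e^h\}.
\end{aligned}
$$

\begin{lem}
{\rm (i)} For almost every $\xi\in\bK^m$ there is $c\ge1$ such that the following holds for all $d,\ell$ and all real $y\ge cd$. If some element of $\cP(d,\ell)$ has level at least $y$ at $\xi$, then some element of $\cP(d,\ell)$ has its level in
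$$
[\,y,\ y+cd\log(3d\ell y)\,].
$$
{\rm (ii)} For almost every $z\in\bK$ with $|z|<1$ there is $c\ge1$ such that the following holds for all $k,h$ and all real $y\ge c\min(k,h)$. If some element of $\cQ(k,h)$ has level at least $y$ at $z$, then some element of $\cQ(k,h)$ has its level in
$$
[\,y,\ y+c\min(k,h)\log(3khy)\,].
$$
\end{lem}

\begin{proof}
(i) It suffices to work in a fixed cube $U$. Let $c_1$ be the constant of Lemma 2 (i), and let $A$ be a positive integer. For each triple of positive integers $(d,\ell,j)$ with $j\ge c_1d$, apply Lemma 1 with
$$
\cF=\cP(d,\ell),\qquad\delta=e^{-j},\qquad v=c_1d,\qquad u=A+2\log(d\ell j).
$$
The union of the resulting sets $Z$ has measure at most $2^n\zeta(2)^3e^{-A}\vol(U)$. Hence almost every $\xi\in U$ lies outside this union for some $A$. At such a point, the existence of a level at least $j$ implies the existence of a level in
$$
[\,j,\ j+c_1d(A+2\log(d\ell j))\,].
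$$
For real $y$ we take $j=\lceil y\rceil$, unless the given level already lies in $[y,j]$.

(ii) The open unit ball of $\bK$ is a countable union of cubes. On each of them, the two parts of Lemma 2 show that every $Q\in\cQ(k,h)$ is $v$-good and has supremum greater than $e^{-v}$, where $v=c_1\min(k,h)$. We conclude as in (i).
\end{proof}

\section{Filling the gaps}

The gaps allowed by Lemma 3 (i) are longer than $d$. They could be filled by multiplying by integers, but this would cost a factor larger than $e^d$ in the height. Polynomial multipliers are much cheaper.

\subsection{Multipliers of prescribed level}

\begin{lem}
For almost every $z\in\bK$ there is a constant $c$ with the following property. For every real $y\ge0$ and every integer $h\ge c\log(y+2)$, there is a non-zero $Q\in\bZ[X]$ such that
$$
\deg Q\le\frac{66\,y}h,\qquad L(Q)\le e^{3h},\qquad0\le y+\log|Q(z)|\le ch .
$$
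\end{lem}

\begin{proof}
Suppose first that $|z|<1$ and that $z$ satisfies Lemma 3 (ii) with the constant $c_1$. We prove the lemma with $33$ in place of $66$. By taking $c$ large, we may assume that $h$ is as large as we please.

We claim that if $y\ge h$, there is a non-zero $Q\in\bZ[X]$ with $\deg Q\le11y/h$ and $L(Q)\le e^h$ for which the remainder $y'=y+\log|Q(z)|$ satisfies
\begin{equation}\label{step}
0\le y'\le y\qquad\text{and}\qquad y'\le66\,c_1\min(y/h,\,h)\log y .
\end{equation}
Put $k=\lceil10y/h\rceil$, so that $10\le k\le11y/h$. Since $k+1\le y+2\le e^{h/c}$, the integer $H=\lfloor e^h/(k+1)\rfloor$ is at least $e^{h/2}$. Apply \eqref{box} in one variable, with degree $k$ and height $H$, and divide the polynomial obtained by the largest possible power of $X$. This gives an element of $\cQ(k,h)$ of level at least
$$
\frac{(k-1)h}4-\log(6k+6)-k\log\frac1{|z|}\ \ge\ \frac{kh}{10}\ \ge\ y .
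$$
Put $\gamma=c_1\min(k,h)\log(3khy)$. If $y<2\gamma$, take $Q=1$. Otherwise Lemma 3 (ii), applied at $y-\gamma\ge\gamma$, gives an element $Q$ of $\cQ(k,h)$ with level in $[y-\gamma,y]$. In both cases $0\le y'\le\min(y,2\gamma)$. As $3khy\le33y^2\le y^3$, this proves \eqref{step}.

We now apply the claim to $y_0=y$, then to the remainder $y_1$, then to the next remainder $y_2$. We stop earlier if one of these numbers is smaller than $h$. Since $\log y_0\le h$, the bound \eqref{step} gives successively
$$
y_1\ll h^2,\qquad y_2\ll\frac{y_1}h\log y_1\ll h\log h,\qquad y_3\ll\frac{y_2}h\log y_2\ll(\log h)^2\ll h,
$$
with constants depending only on $c_1$. Let $Q$ be the product of the polynomials obtained, with $Q=1$ if $y<h$. It has degree at most $33y/h$ and length at most $e^{3h}$. The number $y+\log|Q(z)|$ is the last remainder, which is non-negative and $O(h)$.

Suppose now that $|z|>1$ and that the first case applies to $1/z$. Put $k=\lfloor66y/h\rfloor$ and $\tilde y=y+k\log|z|$. If $c$ is large, then $\tilde y\le2y$, and the first case applies to $1/z$, $\tilde y$ and $h$. It gives a polynomial $\tilde Q$ of degree at most $33\tilde y/h$, hence at most $k$. The polynomial $Q(X)=X^k\tilde Q(1/X)$ has the same length as $\tilde Q$, and
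$$
y+\log|Q(z)|=\tilde y+\log|\tilde Q(1/z)|.
$$
It therefore has the required properties.
\end{proof}

\subsection{A chain of small values}

\begin{prop}
For almost every $\xi\in\bK^m$ there is a constant $c_0\ge1$ with the following property. Let $d,\ell,h$ be positive integers with
$$
h\ge c_0\lambda,\qquad\text{where}\quad\lambda=\log(3d\ell).
$$
Let $0\le T\le(N(d)\ell)^2$, and assume that some element of $\cP(d,\ell)$ has level at least $T$ at $\xi$. Then there are an integer $r$ with $0\le r\le\min(T/h,e^h)$ and integer polynomials $R_0=1,R_1,\dots,R_r$ such that
\begin{equation}\label{size}
\deg R_i\le d+\frac{c_0d\lambda}h,\qquad L(R_i)\le e^{\ell+3h},
\end{equation}
and such that the numbers $a_i=|R_i(\xi)|$ are non-zero and satisfy
\begin{equation}\label{chain}
e^h\le\frac{a_{i-1}}{a_i}\le e^{c_0h}\quad(1\le i\le r),\qquad a_r\le e^{c_0h-T}.
\end{equation}
\end{prop}

\begin{proof}
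Assume that $\xi$ satisfies Lemma 3 (i) and that $\xi_1$ satisfies Lemma 4. By Fubini's theorem, this holds for almost every $\xi$. Since $N(d)\le(d+1)^m$, we have $\log(N(d)\ell)\ll\lambda$. Hence there is $g=c_1d\lambda$ such that, for every $y\in[g,T]$, some element of $\cP(d,\ell)$ has its level in $[y,y+g]$.

Let $y\in[0,T]$. There is $P\in\cP(d,\ell)$ with
$$
0\le y+\log|P(\xi)|\le2g .
$$
Indeed, we take $P=1$ if $y\le2g$, and otherwise we apply the preceding assertion to $y-g$. As $\log(2g+2)\ll\lambda$, Lemma 4 applies to the number $y+\log|P(\xi)|$ when $c_0$ is large enough. It gives a polynomial $Q$ of degree at most $132g/h$ and length at most $e^{3h}$. The product $R=P\cdot Q(X_1)$ satisfies \eqref{size} if $c_0\ge132c_1$, and its level lies in $[y-c_2h,y]$, where $c_2$ is the constant of Lemma 4.

Put $w=(c_2+1)h$ and $r=\lfloor T/w\rfloor$. For $1\le i\le r$, let $R_i$ be the polynomial $R$ attached to $y=iw$. Two consecutive levels in the sequence $R_0,\dots,R_r$ differ by at least $h$ and at most $(2c_2+1)h$, and the last level is at least $T-(2c_2+1)h$. This gives \eqref{chain} if $c_0\ge2c_2+1$. Finally $r\le T/h$, and $r\le(N(d)\ell)^2\le e^h$ when $c_0$ is large enough.
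\end{proof}

\section{Proof of Theorems 1 and 2}

Fix a point $\xi$ satisfying the Proposition, with $\xi_1\notin\bR$ if $\bK=\bC$. Put
$$
\sigma=\begin{cases}1&\text{if }\bK=\bR,\\ \min(1,|{\rm Im}\,\xi_1|)&\text{if }\bK=\bC,\end{cases}
\qquad\qquad\theta=\frac\sigma{4(1+|\xi_1|)}.
$$
Given $d$ and $H$, we choose the parameters
\begin{equation}\label{param}
\ell=\lceil\log(3NH)\rceil,\qquad\lambda=\log(3d\ell),\qquad h=\lceil A\sqrt{\ell\lambda}\,\rceil .
\end{equation}
Since $1\le\lambda\le2\ell$, we can fix the constant $A$, depending only on $\xi$, so that
$$
h\ge2c_0\lambda\qquad\text{and}\qquad h\ge2\log(2/\theta).
$$
We then have
\begin{equation}\label{compare}
\log 3N\ll\lambda\ll h\ll\ell,\qquad h+\frac{\ell\lambda}h\ll\sqrt{\ell\lambda}\ll E(d,H).
\end{equation}
Every non-zero integer polynomial of degree at most $d$ and height at most $H$ belongs to $\cP(d,\ell)$. We may therefore apply the Proposition with
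$$
T=\min\big(\omega(\xi;d,H),\,(N\ell)^2\big).
$$
Let $R_0,\dots,R_r$ be the resulting chain.

\subsection{Constructing many polynomials}

For $1\le i\le r$, put $K_i=\lfloor\theta a_{i-1}/a_i\rfloor$. Since $\theta e^h\ge1$, we have $K_i\ge\theta a_{i-1}/(2a_i)$ and $K_i\ge1$. Define sets of digits by
$$
\cD_i=\begin{cases}\{k\,;\ 0\le k<K_i\}&\text{if }\bK=\bR,\\ \{k+k'X_1\,;\ 0\le k,k'<K_i\}&\text{if }\bK=\bC,\end{cases}
$$
where $k$ and $k'$ are integers. Consider the polynomials
$$
W=b_1R_1+\dots+b_rR_r,\qquad b_i\in\cD_i .
$$
If $b$ is an element of $\cD_j$, or a difference of two such elements, then
$$
|b(\xi)R_j(\xi)|\le(1+|\xi_1|)K_ja_j\le\frac{\sigma a_{j-1}}4 .
$$
As $a_j\le a_{j-1}/2$, a sum of such terms over the indices $j>i$ has modulus at most $\sigma a_i/2$. Taking $i=0$ shows that
\begin{equation}\label{small}
|W(\xi)|\le1/2 .
\end{equation}

Suppose that two sequences of digits differ for the first time at the index $i$. The values at $\xi$ of their $i$-th digits differ by at least $\sigma$. The values of the two polynomials $W$ thus differ by at least $\sigma a_i-\sigma a_i/2>0$. Hence the polynomials $W$ are pairwise distinct, and their number $M$ is at least $\big((\theta/2)^r/a_r\big)^\kappa$. By \eqref{chain} and $r\le T/h$, we obtain
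\begin{equation}\label{lower}
\frac1\kappa\log M\ge T-c_0h-\frac Th\log\frac2\theta .
\end{equation}

\subsection{Concluding the proof}

By \eqref{size}, \eqref{chain} and $r\le e^h$, each $W$ has degree at most $d'$ and height at most $H'$, where
$$
d'=d+\Big\lfloor\frac{c_0d\lambda}h\Big\rfloor+\kappa-1,\qquad H'=2e^{\ell+(c_0+4)h}.
$$
Put $N'=N(d')$. In the real case, \eqref{small} leaves at most two choices for the constant coefficient of $W$ once the other coefficients are known. In the complex case $\bZ+\bZ\xi_1$ is a lattice in $\bC$, so \eqref{small} leaves $O(1)$ choices for the coefficients of $1$ and $X_1$ once the others are known. Therefore
\begin{equation}\label{upper}
M\ll(2H'+1)^{N'-\kappa}.
\end{equation}
Set $\eta=\lambda/h+(\kappa-1)/d$, which is at most $2$. Then
$$
N'=N\prod_{j=1}^m\frac{d'+j}{d+j}\le N\Big(\frac{d'}d\Big)^m\le N(1+O(\eta)).
$$
Comparing \eqref{lower} with \eqref{upper}, we find
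$$
T\Big(1-\frac1h\log\frac2\theta\Big)\le\Big(\frac N\kappa-1\Big)\ell+O\big(N(h+\eta\ell)\big).
$$
The factor multiplying $T$ is at least $1/2$, so that $T\ll N\ell$ by \eqref{compare}. Hence $T/h\ll N\eta\ell$, and this term can be moved into the error. Since $\ell=\log H+O(\lambda)$, we deduce from \eqref{compare} that
$$
T\le\Big(\frac N\kappa-1\Big)\log H+O\Big(NE(d,H)+(\kappa-1)\frac{N\log H}d\Big).
$$

The bound $T\ll N\ell$ also shows that $T<(N\ell)^2$, and hence $T=\omega(\xi;d,H)$, as soon as $N\ell$ exceeds some constant. Only finitely many pairs $(d,H)$ remain. For them $\omega(\xi;d,H)$ is finite, and it suffices to increase $c$. Theorems 1 and 2 are proved. \qed

\section{Proof of Theorem 3}

Let $t\ge3$, and suppose that $1\le d\le t$ and $\log H\le t$. Then
$$
N=\frac{d^m}{m!}+O(t^{m-1}),\qquad\frac Nd\ll t^{m-1},\qquad E(d,H)\ll\sqrt{t\log t}.
$$
Combining \eqref{box} with Theorem 1 or Theorem 2, we get for almost every $\xi\in\bK^m$
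\begin{equation}\label{asym}
\omega(\xi;d,H)=\frac{d^m\log H}{\kappa\,m!}+O\big(t^{m+1/2}\sqrt{\log t}\,\big).
\end{equation}
Constant polynomials have level at most $0$ and may be ignored. The maximum of $d^m\log H$ over the positive integers $d,H$ with $d+\log H\le t$ is
$$
\frac{m^m}{(m+1)^{m+1}}\,t^{m+1}+O(t^m),
$$
as one sees by taking $d=\lfloor mt/(m+1)\rfloor$ and $H=\lfloor e^{t-d}\rfloor$. This gives the first assertion.

Now let $m=1$. We have $H(P)\le L(P)\le(\deg P+1)H(P)$. Hence $O(u\,|\,\xi)$ lies between the maxima of $\omega(\xi;d,H)$ under the two constraints
$$
d\log2+\log H+\log(d+1)\le\log u\qquad\text{and}\qquad d\log2+\log H\le\log u .
$$
Under either constraint the maximum of $d\log H$ is asymptotic to $(\log u)^2/(4\log2)$. We conclude by \eqref{asym} with $t=2\log u$. \qed

\section{Proof of Theorem 4}

Let $\xi\in\bR^m$ satisfy the Proposition, and keep the parameters \eqref{param}. We build the chain from a slightly smaller degree and length, namely
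$$
d_0=d-\Big\lfloor\frac{c_0d\lambda}h\Big\rfloor\ge\frac d2,\qquad\ell_0=\lfloor\log H-(c_0+4)h\rfloor .
$$
If $\ell_0<\log3N$, then $\log H\ll E(d,H)$ by \eqref{compare}, and $P=0$ is suitable for $c$ large. Assume that $\ell_0\ge\log3N$, and put $N_0=N(d_0)$ and $H_0=\lfloor e^{\ell_0}/N\rfloor$. Then
$$
N_0\ge N\Big(\frac{d_0}d\Big)^m\ge N\Big(1-\frac{mc_0\lambda}h\Big),\qquad\log H_0\ge\log H-O(h).
$$
By \eqref{box}, some element of $\cP(d_0,\ell_0)$ has level at least
$$
T=\max\big(0,\ (N_0-1)\log H_0-d\log\max(1,|\xi|)-\log6N\big).
$$
We have $T\le N_0\ell_0$. Moreover, \eqref{compare} and $d\le N$ give
$$
T\ge(N-1)\log H-O\big(NE(d,H)\big).
$$
Since $\log(3d_0\ell_0)\le\lambda$, the Proposition applies to $d_0,\ell_0,h$ and $T$. The polynomials $R_i$ which it provides have degree at most $d$ and length at most $e^{\ell_0+3h}$.

Put $\beta_0=\beta$, so that $|\beta_0|\le a_0=1$. For $i=1,\dots,r$, let $k_i$ be the integer obtained by rounding $\beta_{i-1}/R_i(\xi)$ towards zero, and put $\beta_i=\beta_{i-1}-k_iR_i(\xi)$. By induction,
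$$
|\beta_i|\le a_i\qquad\text{and}\qquad|k_i|\le\frac{a_{i-1}}{a_i}\le e^{c_0h}.
$$
The polynomial $P=k_1R_1+\dots+k_rR_r$ has degree at most $d$, and its height is at most $re^{c_0h}e^{\ell_0+3h}\le H$. Finally
$$
|P(\xi)-\beta|=|\beta_r|\le e^{c_0h-T}\le H^{-(N-1)}e^{O(NE(d,H))},
$$
as required. \qed

\end{document}
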